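\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{question}{Question}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\CC}{\mathbb C}
\newcommand{\TT}{\mathbb T}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Singular Spectrum over Rotations and in Genus Two]{Singular Spectrum for Interval Translations over Rotations and for Translation Flows in Genus Two}
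\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study whether interval translations can have absolutely continuous spectrum, with no genericity assumption. We prove that a unitary step cocycle over an irrational rotation never has a mixing component. Hence the straight-line flow on a square-tiled surface, or on any branched cover of a torus, has singular spectrum in every direction. By a second method, we show that on a translation surface of genus $g\ge2$, in any direction without saddle connections, the absolutely continuous spectrum has multiplicity at most $g-2$. In genus two the spectrum is therefore singular.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Spectra of interval translations}
A map $T$ of $[0,1)$ into itself is an \emph{interval translation mapping} (ITM) if it is a translation on each piece of a finite partition into half-open intervals \cite{BK}. It has \emph{finite type} if the sets $T^n[0,1)$ are eventually equal, and \emph{infinite type} otherwise. The bijective ITMs are the interval exchange transformations (IETs), which arise as return maps of straight-line flows on translation surfaces.

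Typical IETs which are not rotations are weakly mixing \cite{AF}. Artigiani, Avila, Ferenczi, Hubert and Skripchenko \cite{AAFHS} proved the analogous result for the Bruin--Troubetzkoy and Bruin families of infinite type. They also showed that exceptional parameters can give discrete spectrum. We consider the opposite kind of exception.

\begin{question}
Can an ITM, or a translation flow, have an absolutely continuous component in its spectrum?
\end{question}

As far as we know, this is open even for IETs. Katok \cite{Katok} proved that IETs and translation flows are never mixing, but this does not exclude a mixing component. The Rudin--Shapiro subshift has linear complexity and is not mixing, yet it has a Lebesgue component \cite{Q}.

For almost every parameter the spectrum is singular, because of rigidity. This is due to Veech \cite{V} for IETs, and to Chaika and Hubert \cite{CH} for almost every direction on a given surface. Rigidity can fail, notably for square-tiled IETs over rotations of bounded type \cite{FH}; see \cite{HS} for ITMs. Singularity has been proved for some self-similar and random substitution systems by estimating a Lyapunov exponent \cite{BS,S}. The closest earlier result is due to Guenais \cite{G}, who proved singularity for the circle-valued cocycles over rotations defined by the indicator function of one interval.

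\subsection{Main results}
The classical systems of low complexity with a Lebesgue component are finite extensions of group rotations \cite{MN,Q}. Moreover, every irrational rotation has a measurable two-point extension with a Lebesgue component \cite{HP}. Extensions of rotations are thus the first place to look for an example. We show that finitely many steps never suffice. Write $\TT=\RR/\ZZ$.

\begin{theorem}\label{thm:step}
For all $m,K\ge1$ there is $\kappa>0$ with the following property. Let $\alpha$ be irrational and let $A\colon\TT\to U(m)$ be a step function with at most $K$ discontinuities. Then the operator $Vf(x)=A(x)f(x+\alpha)$ on $L^2(\TT,\CC^m)$ satisfies
\[
\limsup_{k\to\infty}|\langle V^kf,f\rangle|\ge\kappa\|f\|^2\qquad\text{for every } f.
\]
In particular, $V$ has singular spectrum.
\end{theorem}

Here and below, singular spectrum may include eigenvalues. There is no Diophantine condition on $\alpha$ or on the discontinuities, and the values of $A$ need not commute.

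\begin{corollary}\label{cor:step}
The following systems have singular spectrum.
\begin{enumerate}
\item Every extension of an irrational rotation by a step function with values in a compact group.
\item The straight-line flow, in every direction, on every translation surface which is a branched cover of a flat torus. This includes all square-tiled surfaces.
\item Every ITM whose translation amounts lie in one coset $\alpha+\delta\ZZ$, with $\delta>0$, for every invariant probability measure.
\end{enumerate}
\end{corollary}

Our second theorem applies to all translation surfaces.

\begin{theorem}\label{thm:genus}
Consider a translation surface of genus $g\ge2$ and a direction without saddle connections. The absolutely continuous spectrum of the flow in that direction has multiplicity at most $g-2$. In particular, if $g=2$ the spectrum is singular.
\end{theorem}

Only countably many directions are excluded. On a Veech surface the excluded directions are periodic. So the flows on the regular octagon and on the double pentagon, for instance, have singular spectrum in all directions.

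\begin{corollary}\label{cor:four}
Every exchange of four intervals with permutation $(4\,3\,2\,1)$ which satisfies Keane's condition has singular spectrum, for every invariant probability measure.
\end{corollary}

We do not settle the Question in general. It remains open for arbitrary surfaces of genus at least three, and for ITMs of infinite type.

To prove Theorem~\ref{thm:step}, we express limits of correlations as matrix coefficients of a finite-dimensional monodromy representation. The local system we use is a version, on the torus, of Katz's convolution \cite{Katz}. To prove Theorem~\ref{thm:genus}, we use that the vertical and horizontal flows commute away from the singularities. The principle that commutators control absolutely continuous spectrum comes from Kato \cite{Kato} and Voiculescu \cite{Voi}. We prove what we need directly.

\subsection{Organization of the paper}
Section~\ref{sec:step} reduces Theorem~\ref{thm:step} to a statement about flat bundles on punctured tori, which is proved in Section~\ref{sec:flat}. Section~\ref{sec:bound} bounds the multiplicity in terms of the cone angles. This gives Theorem~\ref{thm:genus} unless all the angles are $4\pi$, a case treated in Section~\ref{sec:simple}. The corollaries are derived in the last section.

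\section{Step cocycles over rotations}\label{sec:step}

\subsection{The setup}
Fix $m\ge1$.

\begin{definition}
A \emph{configuration} $\cC=(\Lambda,S,\cF,P)$ consists of a lattice $\Lambda\subset\RR^2$ of covolume one, a non-empty finite set $S$ of \emph{punctures} in the torus $Y=\RR^2/\Lambda$, a flat Hermitian bundle $\cF$ of rank $m$ on $Y\setminus S$, and a measurable section $P$ of $\operatorname{End}\cF$ with $P\ge0$ and $\tr P=1$. It is \emph{parallel} if $P$ is a parallel section.
\end{definition}

Let $v=(t,y)\in\Lambda$ and $p\in Y$. Consider the loop which goes vertically from $p$ to $p+(0,y)$, and then horizontally to $p+v=p$. For almost every $p$ it avoids $S$. Let $h_v(p)$ be the parallel transport along this loop, traversed backwards. The \emph{correlations} of $\cC$ are the numbers
\[
c(v)=\int_Y\tr\bigl(P(p)h_v(p)\bigr)\,dp .
\]
The main step towards Theorem~\ref{thm:step} is the following.

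\begin{proposition}\label{prop:key}
Every parallel configuration has $c(v)\ne0$ for some $v\in\Lambda\setminus\{0\}$.
\end{proposition}

\subsection{Renormalization and limits}
The matrices $D_s=\operatorname{diag}(e^s,e^{-s})$ act on configurations, and the correlation of $D_s\cC$ at $D_sv$ equals that of $\cC$ at $v$. Let $\cK$ be the compact set of lattices of covolume one with no non-zero vector of length less than $1$.

If $\Lambda$ has no non-zero vertical vector, then $D_s\Lambda\in\cK$ for arbitrarily large $s$. Indeed, a lattice outside $\cK$ has, up to sign, exactly one primitive vector of length less than $1$. If $D_s\Lambda\notin\cK$ for all large $s$, this vector comes from a fixed element of $\Lambda$, which must be vertical. The same holds for horizontal vectors as $s\to-\infty$.

In the next lemma, translates of a section are compared by parallel transport.

\begin{lemma}\label{lem:limit}
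Let $\cC_n$ be configurations with $\Lambda_n\in\cK$ and $|S_n|\le K$. Suppose that $P_n$ is invariant under vertical translations. Suppose also that, for each $t$, the $L^1$ distance between $P_n$ and its translate by $(t,0)$ tends to $0$. Then, along a subsequence, there are a parallel configuration $\cC$ with $\Lambda\in\cK$ and matrices $g_n\to I$ such that $\Lambda_n=g_n\Lambda$, $g_n^{-1}S_n\to S$ in the Hausdorff metric, and
\[
c_n(g_nv)\to c(v)\qquad\text{for every } v\in\Lambda .
\]
\end{lemma}

\begin{proof}
We obtain $\Lambda$, $g_n$ and $S$ by compactness, and we identify the tori by $g_n$. The complement of small discs around $S$ is a deformation retract of $Y\setminus S$, and it avoids $S_n$ for large $n$. After choosing a unitary frame at a base point, $\cF_n$ therefore gives a representation $\rho_n\colon\pi_1(Y\setminus S)\to U(m)$. The group is finitely generated, so we may assume that $\rho_n\to\rho$. Let $\cF$ be the flat bundle defined by $\rho$.

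On any compact subset of the universal cover of $Y\setminus S$, and for large $n$, the section $P_n$ becomes a bounded matrix-valued function in the parallel frame. Pass to a weak-$*$ limit $P$. It is non-negative, has trace one and is $\rho$-equivariant. It is locally invariant under vertical and horizontal translations, so it is constant. It thus defines a parallel section.

For almost every $p$, the loop defining $h_v(p)$ avoids $S$. For large $n$, the loop defining the holonomy of $\cC_n$ for $g_nv$ is then homotopic to it in $Y\setminus S$. So the holonomies converge boundedly almost everywhere. Together with the weak-$*$ convergence of $P_n$, this gives the convergence of the correlations.
\end{proof}

\subsection{From cocycles to configurations}

\begin{proof}[Proof of Theorem~\ref{thm:step}, assuming Proposition~\ref{prop:key}]
There is $\kappa=\kappa(m,K)>0$ such that every parallel configuration with $\Lambda\in\cK$ and $|S|\le K$ satisfies
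\begin{equation}\label{eq:kappa}
\sup_{v\ne0}|c(v)|\ge\kappa .
\end{equation}
Otherwise Lemma~\ref{lem:limit} would give a counterexample to Proposition~\ref{prop:key}.

Let $\|f\|=1$, and write $V^kf(x)=A_k(x)f(x+k\alpha)$ for $k\in\ZZ$. On integrable matrix-valued functions, consider the isometry
\[
\Phi G(x)=A(x)G(x+\alpha)A(x)^*.
\]
By the mean ergodic theorem, the averages of $\Phi^j(ff^*)$ converge in $L^1$ to some $P\ge0$ with $\Phi P=P$. Since the rotation is ergodic, $\tr P=1$ almost everywhere. We claim that
\begin{equation}\label{eq:average}
\langle V^kf,f\rangle-\int_\TT\tr(PA_k)\,dx\longrightarrow0\qquad\text{as } k\alpha\to0 \text{ in }\TT .
\end{equation}
By continuity of translations in $L^2$, this holds with $ff^*$ in place of $P$. Next, the cocycle identity gives
\[
\int\tr(A_k\,\Phi G)=\int\tr\bigl(A_k(x+\alpha)\,A(x+k\alpha)^*A(x)\,G(x+\alpha)\bigr)\,dx ,
\]
and $A(x+k\alpha)=A(x)$ outside a set whose measure tends to $0$. So $\int\tr(A_k(\Phi G-G))\to0$ for each $G\in L^1$. We can therefore replace $ff^*$ by any of its ergodic averages, and then by $P$. This proves \eqref{eq:average}.

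We now suspend the cocycle. Let $\Lambda_0=\{(j-k\alpha,k): j,k\in\ZZ\}$. Take the trivial bundle on $\TT\times(-\frac12,\frac12)$. Glue it across the line $y=\frac12$ so that downward transport at $(x,\frac12)$ is $A(x)$. This gives a flat bundle on $\RR^2/\Lambda_0$, with punctures over the discontinuities of $A$. If there are none, add one puncture. Put $P(x,y)=P(x)$ for $|y|<\frac12$. We obtain a configuration $\cC_0$ in which $P$ is invariant under vertical translations, and
\[
c_0(j-k\alpha,k)=\int_\TT\tr(PA_k)\,dx .
\]

Choose $s_n\to\infty$ with $D_{s_n}\Lambda_0\in\cK$. Horizontal translation by $t$ in $D_{s_n}\cC_0$ is translation by $te^{-s_n}$ in $\cC_0$. So Lemma~\ref{lem:limit} applies, and it gives a parallel configuration $\cC$. For $v\in\Lambda\setminus\{0\}$, write $D_{-s_n}g_nv=(t_n,k_n)\in\Lambda_0\setminus\{0\}$. Then $t_n\to0$, so $k_n\alpha\to0$ in $\TT$. As $\alpha$ is irrational, $|k_n|\to\infty$. By \eqref{eq:average},
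\[
c(v)=\lim_{n\to\infty}\langle V^{k_n}f,f\rangle .
\]
The inequality in the theorem now follows from \eqref{eq:kappa}. By the Riemann--Lebesgue lemma, no non-zero vector has an absolutely continuous spectral measure.
\end{proof}

\section{Flat bundles on punctured tori}\label{sec:flat}

In this section we prove Proposition~\ref{prop:key}. Suppose that it is false, and fix a counterexample $\cC$ with the smallest number of punctures.

\subsection{Removing aligned punctures}
Let $B=Y\setminus(S-S)$. Note that $0\notin B$.

\begin{lemma}\label{lem:aligned}
The lattice $\Lambda$ has no non-zero vertical or horizontal vector. The points $(0,y)$ and $(t,0)$ belong to $B$ for all $y\neq0$ and $t\ne0$.
\end{lemma}

\begin{proof}
Suppose that $v\in\Lambda\setminus\{0\}$ is vertical or horizontal. Then $h_{jv}=h_v^j$, so $j\mapsto c(jv)$ is the Fourier transform of a probability measure on the circle. The punctures cut $Y$ into finitely many cylinders in the direction of $v$, and the eigenvalues of $h_v$ are constant on each of them. The measure therefore has finite support, and $\limsup_j|c(jv)|=1$. This is a contradiction.

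Suppose next that two distinct punctures are joined by a vertical segment. Apply Lemma~\ref{lem:limit} to $D_{s_n}\cC$, where $s_n\to\infty$ and $D_{s_n}\Lambda\in\cK$. The two punctures merge, so the limit is a counterexample with fewer punctures. For a horizontal segment, let $s_n\to-\infty$ instead.
\end{proof}

\subsection{The cohomological interpretation of the correlations}
For $w\in B$, let $Y_w=Y\setminus(S\cup(S-w))$. Let $\cL_w$ be the flat bundle on $Y_w$ with fibre $\Hom(\cF_{p+w},\cF_p)$ at $p$. Consider the finite-dimensional space
\[
\cE_w=H^1_c(Y_w;\cL_w),\qquad\text{with the pairing}\quad
\langle\omega,\omega'\rangle=\int\tr(\omega\wedge\omega'^*).
\]
The surfaces $Y_w$ form a fibre bundle over $B$, and the $\cL_w$ are restrictions of a single flat bundle on $(Y\setminus S)^2$. Hence the $\cE_w$ form a local system $\cE$ on $B$, and the pairing is flat.

Transport in $\cE$ along a path $w(\sigma)$ is described as follows. Choose an isotopy $\phi_\sigma$ of $Y$ which fixes $S$ and takes $S-w(0)$ to $S-w(\sigma)$. Then identify $\cL_{w(0)}$ with $\phi_\sigma^*\cL_{w(\sigma)}$ by transport in $\cF$ along the tracks $\phi_\sigma(p)$ and $\phi_\sigma(p)+w(\sigma)$.

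A closed $\cL_w$-valued $1$-form $\omega$ with bounded measurable coefficients also defines a class in $\cE_w$. Indeed, near each puncture it has a unique primitive tending to $0$ at the puncture. This primitive is Lipschitz, and it is single-valued by uniqueness. Subtracting the differential of a cut-off of it makes $\omega$ compactly supported. By Stokes' theorem, the pairing of two such classes is still given by the integral above.

For $y>0$, let $a_y(p)\colon\cF_{p+(0,y)}\to\cF_p$ be vertical transport followed by $P(p)$. For $t>0$, let $b_t(p)\colon\cF_{p-(t,0)}\to\cF_p$ be horizontal transport. Denote the coordinates of $p$ by $(p_1,p_2)$. In flat local frames, $a_y$ depends only on $p_1$ and $b_t$ depends only on $p_2$. So we have classes
\[
e(y)=[a_y\,dp_1]\in\cE_{(0,y)},\qquad e'(t)=[b_t\,dp_2]\in\cE_{(-t,0)} .
\]
If $v=(t,y)\in\Lambda$, then $(0,y)=(-t,0)$ in $Y$ and $Ph_v=a_yb_t^*$. Therefore
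\begin{equation}\label{eq:cup}
\langle e(y),e'(t)\rangle=c(v)=0 .
\end{equation}

\begin{lemma}\label{lem:flat}
The section $e$ is flat along the vertical ray, and $e'$ is flat along the horizontal ray. For small $\eps>0$, transport $e(\eps)$ from $(0,\eps)$ to $(-\eps,0)$ along the quarter circle centred at $0$. The pairing of the result with $e'(\eps)$ is $1+O(\eps^2)$.
\end{lemma}

\begin{proof}
When $w$ moves vertically, we can choose an isotopy which moves all points vertically. It preserves $dp_1$. All the tracks are vertical, so it also identifies the sections $a_y$ with each other. Hence $e$ is flat. For $e'$ we use a horizontal isotopy.

For the quarter circle, rotate the discs of radius $2\eps$ centred at the points of $S$, and interpolate to the identity at radius $3\eps$. This can be done with derivatives bounded independently of $\eps$. If $\dist(p,S)>5\eps$, all the transports involved at $p$ take place in a disc without punctures. There the integrand of the pairing is $\tr P\,dp_1\wedge dp_2$. The remaining set has area $O(\eps^2)$, and on it the integrand is bounded.
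\end{proof}

\subsection{End of the proof}
Let $O$ be an open rectangle with sides parallel to the axes, whose closure is embedded in $B$. Trivialize $\cE$ over $O$, and put
\begin{align*}
W(O)&=\operatorname{span}\{e(y): y>0,\ (0,y)\in O\},\\
W'(O)&=\operatorname{span}\{e'(t): t>0,\ (-t,0)\in O\}.
\end{align*}
The vertical ray meets $O$ in full vertical segments, and $e$ is constant on each of them. The same holds for $e'$ and horizontal segments. Every vertical segment crosses every horizontal one. So, by \eqref{eq:cup}, the spaces $W(O)$ and $W'(O)$ are orthogonal.

For $w\in B$, the space $W(O)$ decreases as $O$ shrinks to $w$. By finite dimensionality it stabilizes, at a subspace $W_w\subset\cE_w$. Define $W'_w$ in the same way. These two spaces are orthogonal, and we have $e(y)\in W_{(0,y)}$ and $e'(t)\in W'_{(-t,0)}$.

Let $B_0\subset B$ be the set where $\dim W_w$ is minimal. For $w'$ close to $w$ we have $W_{w'}\subset W_w$. So $B_0$ is open, and $W$ is a flat subbundle over $B_0$. Since $e$ is flat along the ray, transport along a vertical segment in $B$ preserves the family $W$. Hence $B_0$ is invariant under such segments.

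Vertical half-lines are dense in $Y$, by Lemma~\ref{lem:aligned}. It follows that $B_0$ contains every point which has a vertical half-line in $B$. The other points of $B$ lie on finitely many vertical segments joining points of $S-S$. By Lemma~\ref{lem:aligned} again, none of these closed segments contains $0$. Thus $W$ is a flat subbundle over a punctured neighbourhood of $0$.

For small $\eps$, the transport of $e(\eps)$ along the quarter circle therefore lies in $W_{(-\eps,0)}$. So it is orthogonal to $e'(\eps)$. This contradicts Lemma~\ref{lem:flat}, and completes the proofs of Proposition~\ref{prop:key} and Theorem~\ref{thm:step}. \qed

\section{A bound on the absolutely continuous multiplicity}\label{sec:bound}

\subsection{The setup}
Let $X$ be a translation surface with cone angles $2\pi n_1,\dots,2\pi n_s$, where $n_i\ge2$ and $\sum(n_i-1)=2g-2$. Let $\varphi_\tau$ and $\psi_t$ be the vertical and horizontal flows, and let $U_\tau f=f\circ\varphi_\tau$. We assume that there is no vertical saddle connection. Suppose that the absolutely continuous spectrum of $U_\tau$ has multiplicity at least $r\ge1$ on a compact set $E\subset\RR$ of positive measure.

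\begin{proposition}\label{prop:bound}
We have $\displaystyle r\le\frac12\sum_{i=1}^s\cot\frac{\pi}{2n_i}$.
\end{proposition}

Note that $\cot\frac{\pi}{2n}=\sum_{j=1}^{n-1}\sin\frac{\pi j}{n}\le n-1$, and that the inequality is strict for $n\ge3$. So the proposition implies Theorem~\ref{thm:genus} unless all the $n_i$ equal $2$. In that case it gives $r\le g-1$.

At a singularity of angle $2\pi n$ there are $n$ horizontal \emph{prongs} $L_j$ pointing left and $n$ prongs $R_j$ pointing right, with $j\in\ZZ/n\ZZ$. We label them so that $L_j$ and $R_j$ bound an upper half-disc, while $L_j$ and $R_{j+1}$ bound a lower half-disc. Let $\Gamma_\delta$ be the union of all the prongs, cut at a small length $\delta$. We write $u(L_j,a)$ for the value of $u$ at distance $a$ along $L_j$. As there are no vertical saddle connections, we have:
\begin{equation}\label{eq:noreturn}
\text{\parbox{.8\textwidth}{for every $T$ there is $\delta>0$ such that no vertical segment of length in $(0,T]$ has both endpoints on $\Gamma_\delta$.}}
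\end{equation}

Let $\cD$ be the domain of the generator $\partial_y$ of $U_\tau$. Restriction to $\Gamma_\delta$ is a bounded map from $\cD$, with the graph norm, to $L^2(\Gamma_\delta)$.

Put $\mu=|E|/2\pi$. Choose $f_1,\dots,f_r$ with orthogonal cyclic subspaces and with spectral measures $1_E\,d\theta/2\pi$. Let $\cH\subset\cD$ be the sum of these subspaces. For $h\in L^2(X)$ and $u\in L^2(\Gamma_\delta)$, define functions with values in $\CC^r$ by
\[
G_h(\tau)=\bigl(\langle U_\tau f_l,h\rangle_X\bigr)_{l},\qquad
F_u(\tau)=\bigl(\langle U_\tau f_l,u\rangle_{\Gamma_\delta}\bigr)_{l}.
\]
By Plancherel's theorem, $h\mapsto G_h$ is an antilinear isometry from $\cH$ into $L^2(\RR,\CC^r)$, and it vanishes on $\cH^\perp$. Restriction is bounded on $\cH$, so $F_u=G_h$ for some $h\in\cH$. In particular, $F_u$ is square integrable and its Fourier transform is supported in $E$.

Given $\eps>0$, fix $\chi\in C_c^\infty(\RR)$ such that $\hat\chi(\theta)=\int\chi(\sigma)e^{-i\theta\sigma}d\sigma$ is real and
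\[
\hat\chi\ge1\text{ on }E,\qquad\|\chi\|_2^2\le\mu+\eps .
\]
To find one, take a smooth majorant of $(1+\eps')1_E$ close to $1_E$ in $L^2$, and cut off its inverse Fourier transform symmetrically. For $u\in L^2(\Gamma_\delta)$, define $\tilde u\in L^2(X)$ by $\tilde u(\varphi_\sigma p)=\chi(\sigma)u(p)$ for $\sigma\in\operatorname{supp}\chi$, and by $0$ elsewhere. By \eqref{eq:noreturn}, this makes sense when $\delta$ is small, and then $\|\tilde u\|=\|\chi\|_2\|u\|$.

\begin{lemma}\label{lem:bessel}
If $\delta$ is small enough in terms of $\eps$, then for all $u\in L^2(\Gamma_\delta)$,
\[
\|F_u\|^2+\|G_{\tilde u}-F_u\|^2+\dist(\tilde u,\cH)^2\le(\mu+\eps)\|u\|^2 .
\]
\end{lemma}

\begin{proof}
We have $\|G_{\tilde u}\|^2+\dist(\tilde u,\cH)^2=\|\tilde u\|^2\le(\mu+\eps)\|u\|^2$. Moreover, $G_{\tilde u}(\tau)=\int\overline{\chi(\sigma)}F_u(\tau+\sigma)\,d\sigma$. So $G_{\tilde u}$ is obtained from $F_u$ by the Fourier multiplier $\hat\chi$. On $E$ we have $\hat\chi^2\ge1+(\hat\chi-1)^2$.
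\end{proof}

\subsection{A commutator identity}
Fix a small $\delta$. For $N\ge1$, put
\[
k_N(t)=\frac N2e^{-N|t|}\Bigl(1-\frac{|t|}\delta\Bigr)_+,\qquad
M_Nf=\int k_N(t)\,f\circ\psi_t\,dt .
\]
Then $M_N\to I$ strongly as $N\to\infty$. Let $C_N$ be the self-adjoint operator on $L^2(\Gamma_\delta)$ with quadratic form
\[
\langle C_Nu,u\rangle=2\operatorname{Re}\sum_{\text{sing.}}\sum_j\iint k_N(a+b)\bigl(u(R_{j+1},b)-u(R_j,b)\bigr)\overline{u(L_j,a)}\,da\,db .
\]

\begin{lemma}\label{lem:commutator}
The operator $C_N$ is of trace class. The absolute values of its negative eigenvalues have sum at most $\frac12\sum_i\cot\frac\pi{2n_i}$. If $(u_\nu)$ is an orthonormal basis of eigenvectors, with eigenvalues $c_\nu$, then
\begin{equation}\label{eq:identity}
\sum_{l}\langle M_Nf_l,f_l\rangle
=-\sum_\nu c_\nu\int_0^\infty|F_{u_\nu}|^2\,d\tau
=\sum_\nu c_\nu\int_{-\infty}^0|F_{u_\nu}|^2\,d\tau .
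\end{equation}
\end{lemma}

\begin{proof}
Let $H_N$ be the operator with kernel $k_N(a+b)$. The function $(1-|t|/\delta)_+$ is the Fourier transform of a probability measure. So $H_N$ is an average of the rank one operators with kernels
\begin{equation}\label{eq:rankone}
\tfrac N2\,e^{(-N+i\xi)a}e^{(-N+i\xi)b},\qquad\xi\in\RR,
\end{equation}
and each of these has trace norm at most $\frac14$. Let $Z$ be the cyclic shift on $\CC^n$. At a singularity of angle $2\pi n$, the non-zero eigenvalues of $C_N$ are plus and minus the singular values of $H_N\otimes(Z-I)$. The singular values of $Z-I$ are the numbers $2\sin\frac{\pi j}n$, whose sum is $2\cot\frac\pi{2n}$. This proves the first two assertions.

Let $f\in\cD$ and $0<t<\delta$. The function $f(\psi_tp)\overline{f(p)}$ is absolutely continuous along almost every vertical line, except where $p$ crosses a prong $L_j$ at a distance $a<t$. Just above such a point, $\psi_tp$ is near $R_j$. Just below it, $\psi_tp$ is near $R_{j+1}$. The flow preserves area, so the integral of the vertical derivative is minus the integral of the jumps. That is,
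\begin{multline*}
\frac d{d\tau}\Big|_{\tau=0}\langle(U_\tau f)\circ\psi_t,U_\tau f\rangle\\
=\sum_{\text{sing.}}\sum_j\int_0^t\bigl(f(R_{j+1},t-a)-f(R_j,t-a)\bigr)\overline{f(L_j,a)}\,da .
\end{multline*}
For $-t$ we get the complex conjugate. Integrating against $k_N$, we find that $Q(\tau)=\langle M_NU_\tau f_l,U_\tau f_l\rangle$ satisfies
\[
Q'(\tau)=\langle C_NU_\tau f_l,U_\tau f_l\rangle_{\Gamma_\delta}.
\]

To obtain \eqref{eq:identity}, it remains to check that $Q(\tau)\to0$ as $\tau\to\pm\infty$. The functions $U_\tau f_l$ are bounded in $\cD$, and they tend weakly to $0$ by absolute continuity. Away from $\overline{\Gamma_\delta}$, the operator $M_N$ is a horizontal convolution with a Lipschitz kernel in flat coordinates. So $M_NU_\tau f_l$ is bounded in $H^1_{\rm loc}(X\setminus\overline{\Gamma_\delta})$. By Rellich's theorem it tends to $0$ in $L^2_{\rm loc}$ there. Finally, the set $\bigcup_{|\sigma|<\eta}\varphi_\sigma\Gamma_{2\delta}$ contains a neighbourhood of $\overline{\Gamma_\delta}$, up to a null set. By the boundedness of restriction, the integral of $|U_\tau f_l|^2$ over it is $O(\eta)$, uniformly in $\tau$. Hence $Q(\tau)\to0$.
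\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:bound}]
Given $\eps$, choose $\delta$ as in Lemma~\ref{lem:bessel}. By Lemma~\ref{lem:commutator},
\[
\sum_l\langle M_Nf_l,f_l\rangle\le(\mu+\eps)\cdot\frac12\sum_i\cot\frac\pi{2n_i}.
\]
The left-hand side tends to $r\mu$ as $N\to\infty$. Now let $\eps\to0$.
\end{proof}

\section{Surfaces with simple zeros}\label{sec:simple}

We keep the previous notation. We assume that all the cone angles are $4\pi$ and that $r=g-1=s/2$, so that Proposition~\ref{prop:bound} is an equality. We will show that this forces certain functions to be almost orthogonal, although they overlap.

\subsection{The case of equality}
Fix a small $\delta$. Let $p$ be a singularity and let $h\in L^2(0,\infty)$ be real. Define $u^\pm=u^\pm_{p,N}(h)\in L^2(\Gamma_\delta)$, supported on the prongs of $p$, by
\[
u^\pm(L_j,a)=(-1)^j\sqrt N\,h(Na),\qquad u^\pm(R_j,a)=\pm(-1)^j\sqrt N\,h(Na).
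\]
Thus $u^-$ is an odd function on the diameter of each \emph{upper} half-disc, with opposite signs on the two of them. The same is true of $u^+$ and the two \emph{lower} half-discs.

\begin{lemma}\label{lem:equality}
For every $p$ and $h$, as $N\to\infty$,
\[
\|F_{u^\pm}\|^2-\mu\|u^\pm\|^2\to0,\qquad
\int_{-\infty}^0|F_{u^+}|^2\to0,\qquad
\int_0^\infty|F_{u^-}|^2\to0 .
\]
\end{lemma}

\begin{proof}
The functions $u^\pm$ concentrate on arbitrarily short prongs. So Lemma~\ref{lem:bessel} gives, for every $h$,
\begin{equation}\label{eq:upper}
\|F_{u^\pm}\|^2\le\mu\|u^\pm\|^2+o(1).
\end{equation}
First take $h(a)=e^{-a}/\sqrt2$, so that $\|u^\pm\|\to1$. By \eqref{eq:rankone} and dominated convergence, $H_N$ differs by $o(1)$ in trace norm from the operator with kernel $\frac N2e^{-N(a+b)}$. Hence
\[
C_N=\frac12\sum_p\bigl(\langle\cdot,u_p^-\rangle u_p^--\langle\cdot,u_p^+\rangle u_p^+\bigr)+o(1)
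\]
in trace norm. Now \eqref{eq:identity} becomes
\[
s\mu+o(1)=\sum_p\int_0^\infty\bigl(|F_{u_p^+}|^2-|F_{u_p^-}|^2\bigr)
=\sum_p\int_{-\infty}^0\bigl(|F_{u_p^-}|^2-|F_{u_p^+}|^2\bigr)+o(1).
\]
Each sum has $s$ terms, so the lemma for this $h$ follows from \eqref{eq:upper}. Rescaling $N$ gives the lemma for $h(a)=e^{-ca}$, for any $c>0$.

The functions $h$ which satisfy the lemma form a closed linear subspace. For the first assertion, linearity follows from \eqref{eq:upper} and the parallelogram identity. Since the exponentials span a dense subspace of $L^2(0,\infty)$, we are done.
\end{proof}

Fix compactly supported $h,h'$ and two singularities $p,q$, possibly equal. Put $u=u^-_{p,N}(h)$ and $u'=u^+_{q,N}(h')$. We claim that, for $0<\eps\le1$,
\begin{equation}\label{eq:orth}
\limsup_{N\to\infty}\ \sup_{\tau_0\ge0}\,|\langle U_{-\tau_0}\tilde u,\tilde u'\rangle|\le C\sqrt\eps ,
\end{equation}
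with $C$ independent of $\eps$. Indeed, by Lemmas~\ref{lem:bessel} and~\ref{lem:equality}, the vector $\tilde u$ is within $O(\sqrt\eps)+o(1)$ of $\cH$, and $G_{\tilde u}$ is within the same distance of $F_u$. The same holds for $u'$. Up to such an error, the inner product therefore has the same modulus as that of $F_u(\cdot+\tau_0)$ and $F_{u'}$. By Lemma~\ref{lem:equality}, the first of these functions concentrates on $\tau<0$ and the second on $\tau>0$.

\subsection{Close approaches of separatrices}
Fix a singularity $p$, and let $\gamma_1,\gamma_2$ be the two upward separatrices starting from it, parametrized by length. When one of them crosses $\Gamma_\delta$ at a positive time, we call the distance along the prong the \emph{depth} of the crossing. Let $d(\tau)$ be the least depth of a crossing of $\gamma_1$ or $\gamma_2$ up to time $\tau$. Without vertical saddle connections, separatrices are dense. So the step function $d$ decreases to $0$.

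\begin{lemma}\label{lem:records}
Let $\beta=2^{1/(4s)}$. There are arbitrarily large times $\tau_0$ with $d(\tau_0^-)\ge\beta\,d(\tau_0)$.
\end{lemma}

\begin{proof}
There are $4s$ prongs. Among any $4s+1$ consecutive jumps of $d$, two occur on the same prong, at times $\tau<\tau'$ and with depths $a>a'$. The segment between these two crossings has length $a-a'<d(\tau^-)$. It can therefore be pushed down for time $\tau$ without meeting a singularity, until one of its endpoints reaches $p$. The other endpoint is then a crossing of depth $a-a'$ at time $\tau'-\tau$. Hence $a-a'\ge d(\tau'^-)>a'$. So $d$ is at least halved in the course of $4s$ jumps.
\end{proof}

\subsection{End of the proof}
Let $\tau_0$ be a large time as in Lemma~\ref{lem:records}, and put $a=d(\tau_0)$. After relabelling, $\gamma_1(\tau_0)$ lies on a prong of a singularity $q$, at depth $a$. It lies on the diameter of a lower half-disc $\Delta$ at $q$. All crossings before $\tau_0$ have depth at least $\beta a$.

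Fix a real odd function $\zeta$ supported in $[-\frac12,\frac12]$, with $\int\zeta^2=1$. Let $x$ be the signed horizontal coordinate on a diameter. Define $u$ to be $a^{-1/2}\zeta(x/a)$ on the diameter of the upper half-disc at $p$ which contains the start of $\gamma_1$. On the other upper diameter at $p$, let $u$ be the opposite function. Define $u'$ to be
\[
a^{-1/2}\bigl(\zeta(x/a-1)+\zeta(x/a+1)\bigr)
\]
on the diameter of $\Delta$, and the opposite function on the other lower diameter at $q$. Up to sign, these are the functions of \eqref{eq:orth}, with $N=1/a$ and with $h,h'$ fixed.

We now compute the inner product in \eqref{eq:orth} directly. Let $\Theta(\sigma)=\int\chi(\sigma')\overline{\chi(\sigma'+\sigma)}\,d\sigma'$. The support of $u$ flows up in two strips of width $a$, around $\gamma_1$ and $\gamma_2$. Neither strip meets a singularity before time $\tau_0$. By \eqref{eq:noreturn}, when $a$ is small, each strip crosses $\Gamma_{2a}$ at most once during the times $\tau$ with $\tau_0-\tau\in\operatorname{supp}\Theta$. The first strip does so at time $\tau_0$, where it matches one of the two bumps of $u'$ exactly. Therefore
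\begin{equation}\label{eq:overlap}
\langle U_{-\tau_0}\tilde u,\tilde u'\rangle=\Theta(0)+b\,\Theta(\tau_0-\tau_2),
\end{equation}
where the last term comes from the second strip.

Here $b=0$ if that strip does not meet the support of $u'$ during these times. Otherwise, $\gamma_2(\tau_2)$ lies on a lower diameter at $q$, with some coordinate $x'$. We then have $b=-R(x'/a)$ if this is the diameter of $\Delta$, and $b=R(x'/a)$ if it is not, where
\[
R(\xi)=\int\zeta(x-\xi)\bigl(\zeta(x-1)+\zeta(x+1)\bigr)\,dx .
\]
The function $R$ is continuous and compactly supported. By the Cauchy--Schwarz inequality, $-1<R\le1$, and $R(\xi)=1$ only for $\xi=\pm1$.

We claim that there is $\eta>0$, independent of $\eps$ and of the large time $\tau_0$, such that
\begin{equation}\label{eq:nocancel}
b\ge-1+\eta\qquad\text{or}\qquad|\tau_2-\tau_0|\ge\eta .
\end{equation}
Suppose that both inequalities fail, with $\eta$ small. Then $\gamma_2(\tau_2)$ lies on the diameter of $\Delta$, at depth less than $\beta a$. In particular $\tau_2\ge\tau_0$. Also, $\gamma_2$ has no crossing during $[\tau_0,\tau_2)$, because two crossings cannot be arbitrarily close in time.

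The segment of the diameter joining $\gamma_1(\tau_0)$ to $\gamma_2(\tau_2)$ has length less than $2\beta a$. Push it down for time $\tau_0$. Along the way, neither endpoint has a crossing of depth less than $\beta a$, so the segment meets no singularity. At the end, it joins $p$ to $\gamma_2(\tau_2-\tau_0)$. If $\tau_2=\tau_0$, then either $\gamma_1=\gamma_2$ or there is a saddle connection shorter than $2\beta a$. If $\tau_2>\tau_0$, then $\gamma_2$ has a crossing at a time less than $\eta$. All of these are impossible for small $a$ and $\eta$, which proves \eqref{eq:nocancel}.

By the choice of $\chi$, we have $\Theta(0)\ge\mu$ and
\[
|\Theta(\sigma)|\le\Bigl|\int_Ee^{i\theta\sigma}\frac{d\theta}{2\pi}\Bigr|+\eps .
\]
The integral has modulus at most $\mu$, and its supremum over $|\sigma|\ge\eta$ is strictly less than $\mu$. By \eqref{eq:nocancel}, the modulus of \eqref{eq:overlap} is therefore at least $c_0-\eps$, where $c_0>0$ does not depend on $\eps$ or $\tau_0$. Fix $\eps$ small and let $\tau_0\to\infty$. We obtain a contradiction with \eqref{eq:orth}. Hence $r\le g-2$, and Theorem~\ref{thm:genus} is proved. \qed

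\section{Examples of interval translations with singular spectrum}

We finish by deriving the two corollaries. We use the standard fact that a map has singular spectrum if and only if its suspension flow under a constant roof does.

\begin{proof}[Proof of Corollary~\ref{cor:step}]
(1) By the Peter--Weyl theorem, the Koopman operator is a direct sum of operators as in Theorem~\ref{thm:step}.

(2) If the direction is rational on the torus, the flow is completely periodic and has discrete spectrum. Otherwise, take a closed transverse geodesic on the torus which avoids the branch points. The return time to its preimage is constant. The return map is an extension of an irrational rotation by a step function with values in the permutations of the sheets. Apply Theorem~\ref{thm:step} to the permutation matrices.

(3) We may assume that $\delta\le1$. If $\alpha/\delta$ is rational, all orbits are finite and the spectrum is discrete. Otherwise, the projection $\pi\colon[0,1)\to\RR/\delta\ZZ$ semiconjugates $T$ to a minimal rotation. The number of points of $T^k(\pi^{-1}z)$ is non-increasing in $k$, and it is a right-continuous step function of $z$. Its least value $\ell$, over all $k$ and $z$, is therefore attained on an interval for some $k$. Every orbit of the rotation enters this interval within a bounded time. So, for large $k$, the number equals $\ell$ for all $z$.

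For such $k$, the set $\Omega=T^k[0,1)$ meets every fibre in $\ell$ points, and $T$ is a bijection of $\Omega$. In particular $T$ has finite type. List the points of each fibre in increasing order. Then $T|_\Omega$ becomes an extension of the rotation by a step function with values in the permutations of $\ell$ points. By Theorem~\ref{thm:step}, it has singular spectrum for Lebesgue measure. Any invariant probability measure is carried by $\Omega$ and projects to Lebesgue measure, so it has an invariant density. Multiplication by the square root of this density embeds its Koopman operator in that of Lebesgue measure.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:four}]
The exchange is minimal, so an invariant probability measure has no atoms and has full support. After conjugating by its distribution function, we may assume that it is Lebesgue measure. This preserves the permutation and Keane's condition.

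Let $\lambda_1,\dots,\lambda_4$ be the lengths of the intervals. Starting from the origin, draw the broken line with sides
\[
(\lambda_1,1),\quad(\lambda_2,-1),\quad(\lambda_3,1),\quad(\lambda_4,-1),
\]
and the broken line with the same sides in reverse order. Keane's condition gives $\lambda_1+\lambda_2\ne\lambda_3+\lambda_4$, so these two lines bound an octagon. Gluing corresponding sides yields a surface of genus two. Its vertical flow is the suspension of the exchange under the constant roof $1$. By Keane's condition it has no vertical saddle connection, and Theorem~\ref{thm:genus} applies.
\end{proof}

\begin{thebibliography}{AAFHS26}

\bibitem[AAFHS26]{AAFHS} M.~Artigiani, A.~Avila, S.~Ferenczi, P.~Hubert and A.~Skripchenko, \emph{Typical weak mixing and exceptional spectral properties for interval translation mappings}, arXiv:2603.19401.

\bibitem[AF07]{AF} A.~Avila and G.~Forni, \emph{Weak mixing for interval exchange transformations and translation flows}, Ann. of Math. 165 (2007).

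\bibitem[BK95]{BK} M.~Boshernitzan and I.~Kornfeld, \emph{Interval translation mappings}, Ergodic Theory Dynam. Systems 15 (1995).

\bibitem[BS22]{BS} A.~Bufetov and B.~Solomyak, \emph{On substitution automorphisms with pure singular spectrum}, Math. Z. 301 (2022).

\bibitem[CH17]{CH} J.~Chaika and P.~Hubert, \emph{Circle averages and disjointness in typical translation surfaces on every Teichm\"uller disc}, Bull. Lond. Math. Soc. 49 (2017).

\bibitem[FH19]{FH} S.~Ferenczi and P.~Hubert, \emph{Rigidity of square-tiled interval exchange transformations}, J. Mod. Dyn. 14 (2019).

\bibitem[Gue99]{G} M.~Guenais, \emph{Singularit\'e des produits de Anzai associ\'es aux fonctions caract\'eristiques d'un intervalle}, Bull. Soc. Math. France 127 (1999).

\bibitem[HP78]{HP} H.~Helson and W.~Parry, \emph{Cocycles and spectra}, Ark. Mat. 16 (1978).

\bibitem[HS26]{HS} P.~Hubert and A.~Skripchenko, \emph{Rigidity and nonrigidity for interval translation maps}, arXiv:2611.27528.

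\bibitem[Kat68]{Kato} T.~Kato, \emph{Smooth operators and commutators}, Studia Math. 31 (1968).

\bibitem[Kat80]{Katok} A.~Katok, \emph{Interval exchange transformations and some special flows are not mixing}, Israel J. Math. 35 (1980).

\bibitem[Kat96]{Katz} N.~Katz, \emph{Rigid local systems}, Ann. of Math. Stud. 139, Princeton University Press, 1996.

\bibitem[MN84]{MN} J.~Mathew and M.~G.~Nadkarni, \emph{A measure preserving transformation whose spectrum has Lebesgue component of multiplicity two}, Bull. Lond. Math. Soc. 16 (1984).

\bibitem[Que10]{Q} M.~Queff\'elec, \emph{Substitution dynamical systems: spectral analysis}, 2nd ed., Lecture Notes in Math. 1294, Springer, 2010.

\bibitem[Sol24]{S} B.~Solomyak, \emph{A note on spectral properties of random $S$-adic systems}, with an appendix by P.~Hubert and C.~Matheus, preprint, 2024.

\bibitem[Vee84]{V} W.~A.~Veech, \emph{The metric theory of interval exchange transformations I. Generic spectral properties}, Amer. J. Math. 106 (1984).

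\bibitem[Voi79]{Voi} D.~Voiculescu, \emph{Some results on norm-ideal perturbations of Hilbert space operators}, J. Operator Theory 2 (1979).

\end{thebibliography}

\end{document}
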